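\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\deq}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
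\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Uniform Riemann--Roch inequalities]{Uniform Riemann--Roch inequalities, log canonical centers and Frobenius jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a big and nef line bundle $L$ on a complex projective variety of dimension $n$ satisfies $h^0(mL)\leq (L^n)(m+n)^n/n!$ for all $m\geq 0$. This confirms the expectation of Koll\'ar and Matsusaka that the upper half of their Riemann--Roch type inequality does not depend on the canonical class. More generally, on a smooth variety $X$ every line bundle $M$ satisfies $\vol(M-K_X-nL)\leq n!\cdot h^0(M)\leq\vol(M+nL)$. The coefficient $n$ is optimal on the left, and optimal up to a factor of two on the right. Both inequalities come from a sharp bound for the separation of Frobenius jets at general points, after reduction modulo a prime. As an application we bound the rate of convergence of the stability thresholds of a Fano manifold explicitly in terms of its dimension.
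\end{abstract}
\maketitle

\section{Introduction}

The work of Koll\'ar and Matsusaka \cite{KM83} shows that the error in the asymptotic Riemann--Roch theorem is controlled by very little numerical data. The purpose of this article is to show that the error is absorbed by a twist that depends only on the dimension, together with the canonical class in the case of the lower bound. Two local constructions are involved. Over the complex numbers, we make a very general point into a log canonical center as cheaply as possible. In positive characteristic, we turn this center into a basis of the function field over its subfield of $q$-th powers.

\subsection{Riemann--Roch type inequalities}
Let $L$ be a big and nef line bundle on a complex projective manifold $X$ of dimension $n$. By \cite{KM83} in the semiample case, and by \cite{Luo89} in general,
\begin{equation}\label{eq:KM}
\Bigl|\,h^0(X,mL)-\frac{(L^n)}{n!}\,m^n\Bigr|\ \leq\ Q(m)\ ,
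\end{equation}
where $Q$ is a polynomial of degree at most $n-1$ determined by $n$, $(L^n)$ and $(K_X\cdot L^{n-1})$. Curves of large genus show that the canonical class is needed for the lower bound. Koll\'ar and Matsusaka expected that it is not needed for the upper bound (see \cite[\S1.1]{YZ18}). Yuan and Zhang \cite{YZ18} confirmed this when $L$ is globally generated. In general $L$ may have no sections, and the first multiple of $L$ that is globally generated, if there is one, is not bounded in terms of $n$ and $(L^n)$. We settle the general case.

\begin{theorem}[Upper bound without the canonical class]\label{thm:KM}
Let $X$ be a complex projective variety of dimension $n\geq1$, and let $L$ be a big and nef line bundle on $X$. Then
\[
h^0(X,mL)\ \leq\ \frac{(L^n)}{n!}\,(m+n)^n\qquad\text{for all } m\geq 0\ .
\]
\end{theorem}

\noindent There is no restriction on the singularities of $X$.

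\subsection{Sections versus volume}
Theorem \ref{thm:KM} is a special case of a comparison that holds for all line bundles at once. Say that a $\QQ$-divisor $L$ is \emph{admissible} if it is nef and
\[
(L^{\dim Z}\cdot Z)\ \geq\ 1
\]
for every positive dimensional subvariety $Z\subseteq X$ through a very general point, that is, for every such $Z$ not contained in some fixed countable union of proper closed subsets. A big and nef line bundle is admissible, because it restricts to a big and nef line bundle on each subvariety not contained in its augmented base locus. Admissibility is preserved by birational pullback and by adding nef $\QQ$-divisors.

\begin{theorem}[Uniform Riemann--Roch inequalities]\label{thm:main}
Let $X$ be a complex projective manifold of dimension $n\geq1$, and let $L$ be an admissible $\QQ$-divisor, for instance a big and nef line bundle. Then every line bundle $M$ on $X$ satisfies
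\[
\vol(M-K_X-nL)\ \leq\ n!\cdot h^0(X,M)\ \leq\ \vol(M+nL)\ .
\]
\end{theorem}

\noindent No positivity is required of $M$, and there is no error term. Projective space shows that $nL$ cannot be replaced by a smaller multiple of $L$ on the left, nor by a multiple smaller than $\frac{n+1}2L$ on the right. We do not know the best constant on the right.

\subsection{Frobenius jets at general points}
Let $Y$ be a smooth projective variety over an algebraically closed field $\Bbbk$ of characteristic $p$, with function field $K$, and let $q$ be a power of $p$. We say that a line bundle $N$ \emph{generically separates Frobenius $q$-jets} if $H^0(Y,N)$, embedded in $K$ by a rational trivialization, spans $K$ over $K^q$. This does not depend on the trivialization. It is the condition that $H^0(Y,N)\to N/\fm_y^{[q]}N$ be onto for general $y\in Y$, where $\fm_y^{[q]}$ is generated by the $q$-th powers of the elements of $\fm_y$. These maps were studied in \cite{MS14}.

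\begin{theorem}[Separation of Frobenius jets]\label{thm:jets}
Let $X$ be a complex projective manifold of dimension $n\geq1$, and let $L$ be an ample admissible $\QQ$-divisor. Let $h$ be a positive integer such that $H=hL$ is a very ample divisor, and let $\tau>n/h$. Then on a general reduction of $X$ to positive characteristic, $\lfloor\tau q\rfloor H$ generically separates Frobenius $q$-jets for all large $q$.
\end{theorem}

\noindent General reductions are defined in \S\ref{ss:fpt}. The proof has two parts. Proposition \ref{prop:center} constructs a divisor, of class arbitrarily close to $nL$ or smaller, for which a very general point is nearly a log canonical center. Modulo $p$ this gives a single Frobenius jet, the one of highest order. Lemma \ref{lem:socle} shows that at a general point the highest jet accounts for all the others.

\subsection{Examples and applications}
Section \ref{s:examples} discusses the sharpness of the constants and of the hypothesis. In Section \ref{s:applications} we obtain an explicit form of both halves of \eqref{eq:KM} for ample line bundles, and bounds for adjoint linear series and plurigenera. Since Theorem \ref{thm:main} holds with the same constant on every birational model, it also controls filtered linear series. We use this to prove that the thresholds $\delta_m$ and $\delta$ of K-stability satisfy
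\[
\Bigl(\frac{m-2n}{m+n}\Bigr)^{n+1}\ \leq\ \frac{\delta_m(X)}{\delta(X)}\ \leq\ \Bigl(\frac{m+n}{m-2n}\Bigr)^{n+1}
\]
for every Fano manifold $X$ of dimension $n$ and every $m>2n$.

\subsection{Comparison with other work in the literature}
The classical upper bound that depends only on $n$ and $(L^n)$ is $h^0(mL)\leq m^n(L^n)+n$, see \cite[VI.2.15]{Kol96}. Its leading term is too large by a factor of $n!$. Effective upper bounds with the correct leading term were obtained by Yuan--Zhang \cite{YZ18} and Chen \cite{Che15}. Their error terms involve auxiliary data on $X$. For example, \cite[Theorem 1.1]{YZ18} gives $h^0(M)\leq\vol(M)/n!+n(\lambda+1)^{n-1}(B^n)$, where $B$ is big and globally generated, $\lambda\geq0$, and $\lambda B-M$ is pseudo-effective. That result holds in every characteristic, while ours are for characteristic zero.

The Ein--Lazarsfeld conjecture predicts that a big and nef line bundle has Seshadri constant at least $1$ at a very general point \cite[\S5.2]{Laz04}. For ample line bundles it would imply Theorem \ref{thm:jets}, because $\fm^{nq}\subseteq\fm^{[q]}$. We do not prove that conjecture. In the same way, the bound $1/n$ of Ein--K\"uchle--Lazarsfeld \cite{EKL95} gives Theorem \ref{thm:jets} for $\tau>n^2/h$, which through \S\ref{ss:count} already gives our inequalities with $n^2L$ in place of $nL$. Section \ref{s:centers} and \S\ref{ss:socle} are what lead to the optimal coefficient.

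The method of Section \ref{s:centers} comes from OpenAI's proof of Fujita's freeness conjecture \cite{OAI26}. There one minimizes an exponential average over bases and valuations, and excludes positive dimensional centers by a first variation and the Brunn--Minkowski inequality. That proof works near $(n+1)L$ and assumes that the adjoint bundle has a base point, so we give a complete argument in the form that we need. We save one copy of $L$ by Lemma \ref{lem:macaulay} and by using bases adapted to two filtrations, as in \cite{AZ22}. Lemma \ref{lem:socle} is a characteristic $p$ analogue of the differentiation of sections at very general points from \cite{EKL95}, whose effect on leading jets is described in \cite{FL25}. Finally, Frobenius was used in \cite{DH26} to compare volumes with dimensions of linear series on blow-ups of $\PP^n$ at points. In that setting the monomials supply the required basis over the $q$-th powers.

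\section{Log canonical centers at very general points}\label{s:centers}

In this section we work over $\CC$, with $X$, $L$, $h$ and $H=hL$ as in Theorem \ref{thm:jets}. Thus
\begin{equation}\label{eq:degree}
(H^{\dim Z}\cdot Z)\ \geq\ h^{\dim Z}
\end{equation}
for all positive dimensional subvarieties $Z$ through a very general point. Put $R_j\deq H^0(X,jH)$ and $R\deq\bigoplus_{j\geq0}R_j$. After some preliminaries on valuations and on counting monomials, we prove the main result of the section, Proposition \ref{prop:center}.

\subsection{Valuations and thresholds}\label{ss:valuations}
We recall some standard facts, for which we refer to \cite{JM12}. Let $\pi:Y\to X$ be a smooth birational model, let $y_1,\ldots,y_r$ be part of a system of local coordinates at a point of $Y$, and let $u\in\RR^r_{>0}$. The \emph{monomial valuation} $v$ with weights $u$ assigns to a germ the least value of $\langle u,\alpha\rangle$ among the $y^\alpha$ that occur in its Taylor series. The remaining coordinates have weight zero. The log discrepancy is $A(v)=\sum u_i+v(K_{Y/X})$, and the \emph{center} of $v$ is the closure of the image in $X$ of the germ $\{y_1=\ldots=y_r=0\}$. We allow $r=0$, which gives the trivial valuation with center $X$.

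For $x\in X$, let $\Val_x$ be the set of these valuations whose center contains $x$. An effective $\RR$-divisor $D$ is log canonical at $x$ if and only if $v(D)\leq A(v)$ for all $v\in\Val_x$. The log canonical threshold $\lct_x(\fa)$ of a nonzero ideal $\fa\subseteq\fm_x$ is the minimum of $A(v)/v(\fa)$ over the $v\in\Val_x$ with $v(\fa)>0$.

Suppose that $\pi$ is a log resolution of effective divisors $D_1,\ldots,D_N$, and let $E_j$ be the components of their total transforms and of the exceptional locus. Every $v\in\Val_x$ has a \emph{retraction}, which is monomial in the equations of some of the $E_j$, along a component of their intersection. The retraction lies in $\Val_x$, takes the same values as $v$ on the $D_i$, and has log discrepancy at most $A(v)$.

We need a way to add two valuations. The following is a finite version of a convexity property found by Xu--Zhuang \cite{XZ21}.

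\begin{lemma}[Adding valuations]\label{lem:add}
Let $v,w\in\Val_x$, let $f_1,\ldots,f_N\in\cO_{X,x}$ be nonzero, and let $0<\lambda<1$. There exists $v'\in\Val_x$ such that
\[
A(v')\leq A(v)+A(w)\qquad\text{and}\qquad v'(f_i)\geq\lambda\bigl(v(f_i)+w(f_i)\bigr)\ \text{ for all }i\ .
\]
\end{lemma}

\begin{proof}
Put $b_i=v(f_i)+w(f_i)$ and discard the indices with $b_i=0$. If none remain, the trivial valuation works. Otherwise rescale so that $A(v)+A(w)=1$. Choose rational numbers $b'_i\in(\lambda b_i,b_i)$ and an integer $m>0$ such that all $m/b_i'$ are integers. Let $\fa$ be generated by the $f_i^{m/b'_i}$.

The summation formula for multiplier ideals on a smooth variety \cite{JoM08} states that
\[
\cJ\bigl((\fa_1+\ldots+\fa_N)^t\bigr)=\sum\nolimits_{t_1+\ldots+t_N=t,\ t_i\geq0}\cJ(\fa_1^{t_1}\cdots\fa_N^{t_N})\ .
\]
Assume that $\lct_x(\fa)>1/m$. Then $\cJ(\fa^{1/m})$ is trivial at $x$, hence so is one of its summands. This gives $\lambda_i\geq0$ with $\sum\lambda_i=1$ such that $G=\sum(\lambda_i/b'_i)\divi(f_i)$ is klt at $x$. However
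\[
v(G)+w(G)=\sum\lambda_ib_i/b'_i>1=A(v)+A(w)\ ,
\]
a contradiction. Thus $\lct_x(\fa)\leq1/m$. A valuation $v'$ that computes this threshold, scaled so that $A(v')=1$, satisfies $v'(\fa)\geq m$. Therefore $v'(f_i)\geq b'_i$ for all $i$.
\end{proof}

\subsection{Counting monomials}
For a finite set $\Gamma\subset\NN^d$ with $d\geq1$, let
\[
\rho(\Gamma)\deq\bigl(d!\cdot\#\Gamma\bigr)^{1/d}
\]
be the size of the standard simplex of volume $\#\Gamma$. We write $|\beta|$ for the sum of the coordinates of $\beta\in\NN^d$. Both parts of the next lemma are well known; for the second see \cite{GT06}.

\begin{lemma}[Finite sets of exponents]\label{lem:lattice}
Let $\Gamma,\Gamma'\subset\NN^d$ be finite and nonempty. Then
\begin{enumerate}
\item $\sum_{\beta\in\Gamma}|\beta|\geq\bigl(\frac d{d+1}\rho(\Gamma)-\frac d2\bigr)\cdot\#\Gamma$.
\smallskip

\item $\rho(\Gamma+\Gamma'+\{0,1\}^d)\geq\rho(\Gamma)+\rho(\Gamma')$.
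\end{enumerate}
\end{lemma}

\begin{proof}
Let $\square=[0,1]^d$, so that $\Gamma+\square$ has volume $\#\Gamma$.

$(1)$. The integral of the coordinate sum over $\Gamma+\square$ is $\sum_{\beta\in\Gamma}(|\beta|+\frac d2)$. Among subsets of $\RR^d_{\geq0}$ of the same volume, this integral is smallest for the simplex of size $\rho(\Gamma)$. The mean value of the coordinate sum on that simplex is $\frac d{d+1}\rho(\Gamma)$.

$(2)$. Apply Brunn--Minkowski to $(\Gamma+\square)+(\Gamma'+\square)=(\Gamma+\Gamma'+\{0,1\}^d)+\square$.
\end{proof}

The next estimate is a weak form of Macaulay's bound on the growth of Hilbert functions. What matters is that it is uniform in the ideal.

\begin{lemma}[Growth of quotients]\label{lem:macaulay}
There is an integer $c\geq0$ such that for every homogeneous ideal $I\subseteq R$ and every $k\geq c$ we have
\[
\sum_{j<k}\dim(R/I)_j\ \geq\ \frac{k-c}{n+1}\cdot\dim(R/I)_k\ .
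\]
\end{lemma}

\begin{proof}
General elements $x_0,\ldots,x_n\in R_1$ generate a polynomial ring $S$ over which $R$ is finite. Choose $c$ such that $R$ is generated as an $S$-module in degrees at most $c$. Then $(R/I)_{\geq c}$ is a quotient of a direct sum of copies of $S(-c)$. Passing to an initial submodule, we see that its Hilbert function is a sum of Hilbert functions of modules $(S/J)(-c)$, where each $J$ is a monomial ideal.

Fix such a $J$, and let $\Sigma$ be the set of monomials of degree $k-c$ outside $J$. For some $i$, the exponents of $x_i$ in the members of $\Sigma$ add up to at least $\frac{k-c}{n+1}\#\Sigma$. The monomials $\mu/x_i^e$, where $\mu\in\Sigma$ and $1\leq e\leq\deg_{x_i}\mu$, lie outside $J$ and have degree less than $k-c$. They are distinct, because the degree of $\mu/x_i^e$ determines $e$. The lemma follows by summing over the ideals $J$.
\end{proof}

Let $v$ be a valuation as in \S\ref{ss:valuations}. It filters $R$ by the homogeneous ideals $I_\lambda$ spanned by the sections $s$ with $v(s)>\lambda$. A basis of $R_j$ is \emph{adapted} to a filtration if each step of the filtration is spanned by part of the basis. Put
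\[
P_j(v)\deq\int_0^\infty e^{-\lambda}\dim(R/I_\lambda)_j\,d\lambda\ .
\]
At least $\dim(R/I_\lambda)_j$ members of any basis $(s_i)$ of $R_j$ satisfy $v(s_i)\leq\lambda$. Hence
\begin{equation}\label{eq:adapted}
\sum\nolimits_ie^{-v(s_i)}\ \geq\ P_j(v)\ ,\quad\text{with equality if the basis is adapted to }v\ .
\end{equation}
Integrating Lemma \ref{lem:macaulay} gives
\begin{equation}\label{eq:growth}
\sum_{j<k}P_j(v)\ \geq\ \frac{k-c}{n+1}\cdot P_k(v)\qquad\text{for all }k\geq c\ .
\end{equation}

\subsection{Construction of the center}
We now carry out the minimization, following the strategy of \cite{OAI26}.

\begin{proposition}[Approximate log canonical centers]\label{prop:center}
Let $\tau>n/h$, and let $x\in X$ be a very general point. There exist positive integers $a,b,\ell$ with $(a+b)/\ell<\tau$, and a nonzero section $f\in R_a$ vanishing at $x$, such that
\[
\lct_x(f\cdot\fm_x^b)\ <\ \frac1\ell\ <\ \lct_x(f)\ .
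\]
\end{proposition}

\begin{proof}
Put $C_0=h(h^n+n)$ and $C=(1+C_0)^{n+1}$. Choose a real number $\theta$ with $\frac n{(n+1)\tau}<\theta<\frac h{n+1}$, and then an integer $k>c$ so large that
\begin{equation}\label{eq:choice}
h\cdot\frac{k-c}{n+1}-C>\theta k\qquad\text{and}\qquad\frac{nk+c}{(n+1)\theta k}<\tau\ .
\end{equation}
For a basis $\mathbf s=(s_1,\ldots,s_N)$ of $R_k$ and a valuation $v$, define
\[
\Phi(v,\mathbf s)\deq\theta k\cdot A(v)+\log\sum_{i=1}^Ne^{-v(s_i)}\ .
\]
For $x\in X$, let $\varphi(x,\mathbf s)\deq\inf_{v\in\Val_x}\Phi(v,\mathbf s)$ and $\varphi(x)\deq\inf_{\mathbf s}\varphi(x,\mathbf s)$.
\smallskip

\noindent\textbf{Step 1. The infimum is attained, and $\varphi$ is constant on a dense open set $U\subseteq X$.}
Fix $\mathbf s$ and a log resolution $\pi:Y\to X$ of the divisors $\divi(s_i)$, with components $E_j$ as in \S\ref{ss:valuations}. By retraction, $\varphi(x,\mathbf s)$ is the infimum of $\Phi$ over finitely many cones $\RR^J_{\geq0}$ of monomial valuations. Here $J$ runs over the sets of indices such that $x\in\pi(\bigcap_{j\in J}E_j)$. On each cone $A(v)$ and the $v(s_i)$ are linear. Some $s_i$ does not vanish at $x$, so $\Phi(v,\mathbf s)\geq\theta k\cdot A(v)$ on $\Val_x$. Hence the infimum is attained on one of the cones. Its value depends only on the sets $J$ and on the numbers $A(\ord_{E_j})$ and $\ord_{E_j}(s_i)$.

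By resolution of singularities, generic smoothness and Noetherian induction, the variety $\mathcal B$ of bases of $R_k$ is a finite union of locally closed subsets over each of which the divisors $\divi(s_i)$ have a simultaneous log resolution with constant numerical data. Over such a subset, each condition $x\in\pi(\bigcap_{j\in J}E_j)$ is closed in $(x,\mathbf s)$. Therefore $\varphi(x,\mathbf s)$ is a constructible function on $X\times\mathcal B$ with finitely many values. It follows that $\varphi(x)$ is attained, and by Chevalley's theorem it is a constructible function of $x$. This proves the claim.

From now on $x$ is a point of $U$ such that \eqref{eq:degree} holds for all positive dimensional subvarieties through $x$. Fix a minimizing pair $(v,\mathbf s)$. We may assume that $v$ is monomial on a log resolution $\pi:Y\to X$ as above, with positive weights $u_1,\ldots,u_r$ along a component $W$ of $E_1\cap\ldots\cap E_r$. If $r=0$, then $W=Y$. Write $P_j=P_j(v)$. By \eqref{eq:adapted},
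\begin{equation}\label{eq:minimal}
\Phi(v,\mathbf s')=\varphi(x)\quad\text{for every basis $\mathbf s'$ of $R_k$ adapted to $v$}\ .
\end{equation}

\noindent\textbf{Step 2. The center of $v$ is the point $x$.}
Let $Z=\pi(W)$, and assume that $d=\dim Z\geq1$. Since $x\in Z\cap U$, a general point $o\in W$ has the following properties. It lies on no $E_j$ other than $E_1,\ldots,E_r$. Its image $x'=\pi(o)$ lies in $U$ and is a smooth point of $Z$. Finally, $W\to Z$ is smooth at $o$.

Choose $\sigma_0,\ldots,\sigma_d\in R_1$ with $\sigma_0(x')\neq0$ such that the $z_i=\sigma_i/\sigma_0$ are local coordinates on $Z$ centered at $x'$. Local equations $y_1,\ldots,y_r$ of $E_1,\ldots,E_r$, together with the $z_i$, extend to a system of coordinates $(y,z,t)$ on $Y$ centered at $o$. Order the monomials $y^\alpha z^\beta t^\gamma$ first by $\langle u,\alpha\rangle$, then by $|\beta|$, and then lexicographically. This is a well-ordering compatible with multiplication. The \emph{initial exponent} of a nonzero $s\in R_j$ is the least exponent $(\alpha,\beta,\gamma)$ in the Taylor series of $s/\sigma_0^j$. It is additive on products, and $v(s)=\langle u,\alpha\rangle$. Each $R_j$ has a basis with distinct initial exponents, and such a basis is adapted to $v$. Let
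\[
\Gamma_j(\alpha,\gamma)\deq\{\beta\in\NN^d\ \mid\ (\alpha,\beta,\gamma)\text{ is the initial exponent of some }s\in R_j\}\ .
\]
Then
\begin{equation}\label{eq:slices}
P_j=\sum\nolimits_{\alpha,\gamma}e^{-\langle u,\alpha\rangle}\cdot\#\Gamma_j(\alpha,\gamma)\ .
\end{equation}

We first bound the sets $B_j\deq\Gamma_j(0,0)$ from below. If $s\in R_j$ does not vanish on $Z$, then its Taylor series modulo $(y)$ is the Taylor series of $s|_Z$, which involves only $z$. Hence $\#B_j$ is the dimension of the restriction of $R_j$ to $Z$. Monomials in the $\sigma_i$ show that $0\in B_j$ for all $j$, and that $\{0,1\}^d\subseteq B_d$. General sections $x_0,\ldots,x_d\in R_1$ define a finite map $Z\to\PP^d$, whose degree is at least $h^d$ by \eqref{eq:degree}. For a further general $\xi\in R_1$, the function $\xi/x_0$ is a primitive element of the corresponding field extension. Thus the restrictions to $Z$ of $1,\xi,\ldots,\xi^{h^d-1}$ are independent over $\CC[x_0,\ldots,x_d]$. For $j\geq h^d$ we obtain, as in \cite{Som97},
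\[
\#B_j\ \geq\ \sum_{i=0}^{h^d-1}\binom{j-i+d}d\ \geq\ \frac{h^d(j-h^d)^d}{d!}\ .
\]
In particular $\rho(B_j)\geq h(j-h^n)$ for all $j\geq0$.

Now fix $(\alpha,\gamma)$ and abbreviate $\Gamma_j=\Gamma_j(\alpha,\gamma)$. Multiplication of sections gives $\Gamma_i+B_j\subseteq\Gamma_{i+j}$. In particular the $\Gamma_j$ increase with $j$. Suppose that $\Gamma_k\neq\varnothing$, and put $\rho=\rho(\Gamma_k)\geq1$. If $1\leq j\leq k$ and $\Gamma_{k-j}\neq\varnothing$, then
\[
\rho\ \geq\ \rho(\Gamma_{k-j})+hj-C_0\ .
\]
For $j<d$ this is clear. For $j\geq d$ it follows from Lemma \ref{lem:lattice}.(2) and the inclusion $\Gamma_{k-j}+B_{j-d}+\{0,1\}^d\subseteq\Gamma_k$. Comparing a sum with an integral, we deduce that
\[
\sum_{j<k}\#\Gamma_j\ \leq\ \frac1{d!}\sum_{j\geq1}\max\{\rho+C_0-hj,\,0\}^d\ \leq\ \frac{(\rho+C_0)^{d+1}}{h\,(d+1)!}\ \leq\ \frac{\rho+C}{h(d+1)}\cdot\#\Gamma_k\ .
\]
The last step uses that $(\rho+C_0)^{d+1}\leq\rho^{d+1}+C\rho^d$ when $\rho\geq1$. Together with Lemma \ref{lem:lattice}.(1), and since $\frac C{d+1}+\frac12\leq C$, this gives
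\[
\sum_{\beta\in\Gamma_k}|\beta|\ \geq\ d\Bigl(h\sum_{j<k}\#\Gamma_j-C\cdot\#\Gamma_k\Bigr)\ .
\]
The same inequality holds trivially when $\Gamma_k$ is empty.

Let $\mathbf s'=(s_i')$ be a basis of $R_k$ with distinct initial exponents $(\alpha_i,\beta_i,\gamma_i)$. Multiply the last inequality by $e^{-\langle u,\alpha\rangle}$ and sum over $(\alpha,\gamma)$. From \eqref{eq:slices}, \eqref{eq:growth} and \eqref{eq:choice} we get
\begin{equation}\label{eq:moment}
\sum_ie^{-v(s'_i)}|\beta_i|\ \geq\ d\Bigl(h\cdot\frac{k-c}{n+1}-C\Bigr)P_k\ >\ d\,\theta k\,P_k\ .
\end{equation}
Let $v_\varepsilon\in\Val_{x'}$ be the monomial valuation with weights $u$ on $y$ and weight $\varepsilon>0$ on each $z_i$. Near $o$, the divisor $K_{Y/X}$ is supported on $E_1\cup\ldots\cup E_r$. Hence $A(v_\varepsilon)=A(v)+d\varepsilon$. The numbers $\langle u,\alpha\rangle$ form a discrete set, so $v_\varepsilon(s'_i)=v(s'_i)+\varepsilon|\beta_i|$ for all $i$ when $\varepsilon$ is small. By \eqref{eq:moment}, the derivative of $\Phi(v_\varepsilon,\mathbf s')$ at $\varepsilon=0$ is negative. Then \eqref{eq:minimal} gives $\varphi(x')<\varphi(x)$. This is impossible, since both points lie in $U$.
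\smallskip

\noindent\textbf{Step 3. A log canonical divisor.}
Choose $\sigma\in R_1$ with $\sigma(x)\neq0$. Any two filtrations of a finite dimensional vector space have a common adapted basis (see \cite[Lemma 3.1]{AZ22}). By \eqref{eq:minimal} we may therefore assume that $\mathbf s$ is adapted both to $v$ and to the filtration of $R_k$ by the subspaces $\sigma^jR_{k-j}$. Put
\[
p_i\deq\frac{e^{-v(s_i)}}{P_k}\qquad\text{and}\qquad D_1\deq\frac1{\theta k}\sum_ip_i\divi(s_i)\ ,
\]
so that $\sum p_i=1$. The function $\lambda\mapsto\Phi(\lambda v,\mathbf s)$ has a minimum at $\lambda=1$. Its derivative vanishes there, which says that $v(D_1)=A(v)$.

Let $w\in\Val_x$ and $\varepsilon>0$. Apply Lemma \ref{lem:add} to $v$ and $\varepsilon w$, and let $\lambda$ tend to $1$. We obtain
\[
\varphi(x)\ \leq\ \theta k\bigl(A(v)+\varepsilon A(w)\bigr)+\log\sum_ie^{-v(s_i)-\varepsilon w(s_i)}\ .
\]
Equality holds at $\varepsilon=0$, so the derivative of the right side at $0$ is nonnegative. This says that $w(D_1)\leq A(w)$. Thus $D_1$ is log canonical at $x$.
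\smallskip

\noindent\textbf{Step 4. Removing a hyperplane section.}
Write $s_i=\sigma^{m_i}g_i$, with $g_i\in R_{k-m_i}$ and $m_i$ maximal. For $1\leq j\leq k$, the sections $s_i/\sigma^j$ with $m_i\geq j$ form a basis of $R_{k-j}$. Since $v(\sigma)=0$, it follows from \eqref{eq:adapted} and \eqref{eq:growth} that
\[
\sum_ip_im_i\ =\ \frac1{P_k}\sum_{j=1}^k\ \sum_{m_i\geq j}e^{-v(s_i)}\ \geq\ \frac1{P_k}\sum_{j<k}P_j\ \geq\ \frac{k-c}{n+1}\ .
\]
The divisor $D_0\deq\frac1{\theta k}\sum p_i\divi(g_i)$ agrees with $D_1$ near $x$. Its class is $\tau_0H$, where
\[
\tau_0\ =\ \frac{k-\sum p_im_i}{\theta k}\ \leq\ \frac{nk+c}{(n+1)\theta k}\ <\ \tau\ .
\]

Choose a rational number $\eta\in(0,\tau-\tau_0)$. We have $v(D_0)=A(v)$, and by Step 2 both $A(v)$ and $v(\fm_x)$ are positive. Hence there are rational numbers $0<c_i<p_i/(\theta k)$ such that $D=\sum c_i\divi(g_i)$ satisfies
\[
v(D)+\eta\cdot v(\fm_x)>A(v)\ .
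\]
The divisor $D$ passes through $x$, and $\lambda D\leq D_0$ for some $\lambda>1$. Let $\ell$ be a common denominator of $\eta$ and the $c_i$. Then $f=\prod g_i^{\ell c_i}$ has degree $a\leq\ell\tau_0$, and the proposition holds with $b=\ell\eta$.
\end{proof}

\section{Frobenius jets and dimensions of linear series}

In this section we reduce the output of Proposition \ref{prop:center} modulo a prime and prove Theorem \ref{thm:jets}. Theorem \ref{thm:main} then follows from two injections that are dual to each other.

\subsection{$F$-pure thresholds}\label{ss:fpt}
Let $(\cO,\fm)$ be the local ring of a smooth variety at a closed point, over a perfect field of characteristic $p$. For a nonzero ideal $\fa\subseteq\fm$ and a power $q$ of $p$, let $\nu_\fa(q)$ be the largest $r$ such that $\fa^r\not\subseteq\fm^{[q]}$. The ratios $\nu_\fa(q)/q$ are nondecreasing, and their limit is the \emph{$F$-pure threshold} $\fpt(\fa)$, see \cite[\S1]{MTW05}. If $f^r\in\fm^{[q]}$, then $f^{rp}\in\fm^{[qp]}$. These facts give the two implications
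\begin{equation}\label{eq:fpt}
r>q\cdot\fpt(\fa)\ \Longrightarrow\ \fa^r\subseteq\fm^{[q]}\ ,\qquad\qquad r<q\cdot\fpt(f)\ \Longrightarrow\ f^r\notin\fm^{[q]}\ .
\end{equation}

A complex projective manifold $X$, together with finitely many points, line bundles, sections and ideals, has a model over a finitely generated subring $T\subset\CC$. We take the model $\mathcal X\to\Spec T$ to be smooth and projective with geometrically connected fibers. A statement holds for a \emph{general reduction} if there is a dense open subset of $\Spec T$ such that the statement holds for the fiber over each $\overline{\mathbb F}_p$-point of this subset, for every $p$.

Hara and Yoshida \cite[Theorem 6.8]{HY03} proved that, for a fixed exponent, the general reduction of a multiplier ideal is the corresponding test ideal. We use the following consequence; see also \cite[\S3]{MTW05}.

\begin{theorem}[Comparison of thresholds]\label{thm:HY}
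Let $x$ be a point of a complex projective manifold, let $\fa\subseteq\fm_x$ be a nonzero ideal sheaf, and fix a rational number $t>0$. For a general reduction of these data, the $F$-pure threshold of $\fa$ at $x$ is greater than $t$ if and only if $\lct_x(\fa)>t$.
\end{theorem}

\subsection{From the highest jet to all jets}\label{ss:socle}
If $z_1,\ldots,z_n$ generate $\fm$, where $n=\dim\cO$, then the socle of $\cO/\fm^{[q]}$ is the line spanned by $(z_1\cdots z_n)^{q-1}$.

\begin{lemma}[The socle suffices]\label{lem:socle}
Let $Y$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p$, and let $N$ be a line bundle on $Y$. Assume that for each $y$ in a dense set of closed points, some global section of $N$ maps to a generator of the socle of $N/\fm_y^{[q]}N$. Then $N$ generically separates Frobenius $q$-jets.
\end{lemma}

\begin{proof}
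Let $K$ be the function field. Choose an affine open set $\Spec B\subseteq Y$ on which $N$ is trivial and which has \'etale coordinates $z_1,\ldots,z_n$. The monomials $z^\alpha$ with $0\leq\alpha_i<q$ form a basis of $B$ over $B^q$, and of $K$ over $K^q$. Let $\Psi:K\to K^q$ be the coefficient of $(z_1\cdots z_n)^{q-1}$.

Suppose that the conclusion fails. Then a nonzero $K^q$-linear functional on $K$ vanishes on $H^0(Y,N)$. The space of all $K^q$-linear functionals on $K$ has dimension one over $K$. Hence there is a nonzero $g\in K$ such that $\Psi(gs)=0$ for all $s\in H^0(Y,N)$. After shrinking $\Spec B$, we may assume that $g$ is a unit in $B$.

Choose $y\in\Spec B$ and a section $s$ as in the hypothesis. Then $gs$ also generates the socle, so there is a nonzero constant $\lambda$ with
\[
gs\ \equiv\ \lambda\prod\nolimits_i\bigl(z_i-z_i(y)\bigr)^{q-1}\pmod{\fm_y^{[q]}}\ .
\]
The functional $\Psi$ sends the right side to $\lambda$, and it sends $\fm_y^{[q]}$ into $\fm_y$. Therefore $\Psi(gs)$ does not vanish at $y$, a contradiction.
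\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
Let $\mathcal X\to\Spec T$ be a model of $(X,H)$ on which $H$ is relatively very ample. The scheme $\mathcal X$ is integral and has only countably many closed subsets. We can therefore choose a point $x\in X(\CC)$ that lies over the generic point of $\mathcal X$, and to which Proposition \ref{prop:center} applies. Take $a,b,\ell,f$ from that proposition, and fix a rational number $t$ with $1/\ell<t<\lct_x(f)$.

The point $x$ and the section $f$ are defined over a finitely generated ring $T'$ with $T\subseteq T'\subset\CC$. By Theorem \ref{thm:HY}, after inverting an element of $T'$, all their reductions satisfy
\begin{equation}\label{eq:reduced}
\fpt(f)>t\qquad\text{and}\qquad\fpt(f\cdot\fm^b)\leq1/\ell
\end{equation}
at the marked point. The $T$-morphism $\Spec T'\to\mathcal X$ defined by $x$ is dominant. Its image thus contains a dense open set $\mathcal U\subseteq\mathcal X$, and the image of $\mathcal U$ in $\Spec T$ is open and dense.

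Let $Y$ be the fiber of $\mathcal X$ over an $\overline{\mathbb F}_p$-point of this open set. The preimage of $\mathcal U$ is a dense open subset of $Y$, and each of its closed points $y$ lifts to an $\overline{\mathbb F}_p$-point of $\Spec T'$. For each such $y$ we obtain a section $f_y\in H^0(Y,aH)$ that satisfies \eqref{eq:reduced} at $y$.

Put $r=\lfloor q/\ell\rfloor+1$. For all large $q$ we have $r\leq tq$ and $r(a+b)\leq\lfloor\tau q\rfloor$. Neither condition depends on $y$. From \eqref{eq:fpt} and \eqref{eq:reduced} we get
\[
f_y^r\notin\fm_y^{[q]}\qquad\text{and}\qquad f_y^r\cdot\fm_y^{br}\subseteq\fm_y^{[q]}\ .
\]
Choose sections $\sigma_0,\ldots,\sigma_n$ of $H$ such that $\sigma_0(y)\neq0$ and the $z_i=\sigma_i/\sigma_0$ generate $\fm_y$. Let $z^\alpha$ be a monomial of maximal degree such that $f_y^rz^\alpha\notin\fm_y^{[q]}$. Then $|\alpha|<br$, and $f_y^rz^\alpha$ generates the socle. The same is true of the global section
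\[
f_y^r\cdot\sigma_1^{\alpha_1}\cdots\sigma_n^{\alpha_n}\cdot\sigma_0^{\lfloor\tau q\rfloor-ar-|\alpha|}\ \in\ H^0(Y,\lfloor\tau q\rfloor H)\ .
\]
Lemma \ref{lem:socle} finishes the proof.
\end{proof}

\subsection{Proof of the inequalities}\label{ss:count}
We use the continuity and birational invariance of the volume \cite[\S2.2.C]{Laz04}, and Fujita's approximation theorem \cite[Theorem 11.4.4]{Laz04}. Volumes can jump under reduction modulo a prime. For this reason we first reduce each inequality to one that involves only the self-intersection of an ample class.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{The upper bound.} We may assume that $h^0(X,M)>0$. Pass to a smooth model on which the moving part of $|M|$ is free, and replace $M$ by this moving part and $L$ by its pullback. This preserves $h^0(M)$ and does not increase $\vol(M+nL)$. So we may assume that $M$ is globally generated. By continuity we may also add a small ample $\QQ$-divisor to $L$, and assume that $L$ is ample.

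Choose $h$ with $H=hL$ very ample, and a rational number $\tau>n/h$. Let $Y$ be a general reduction of $X$, with function field $K$. Then $M$ is globally generated and $H$ is very ample on $Y$, and $h^0(Y,M)=h^0(X,M)$. By Theorem \ref{thm:jets}, for large $q$ there are sections
\begin{equation}\label{eq:basis}
g_1,\ldots,g_{q^n}\in H^0(Y,\lfloor\tau q\rfloor H)\quad\text{that form a basis of $K$ over $K^q$}\ .
\end{equation}
It follows that the map
\[
H^0(Y,M)^{\oplus q^n}\longrightarrow H^0\bigl(Y,qM+\lfloor\tau q\rfloor H\bigr)\ ,\qquad(s_i)\longmapsto\sum\nolimits_is_i^qg_i
\]
is injective. It is semilinear with respect to an automorphism of the ground field, so it gives an inequality of dimensions. Let $q'\geq q$ be the least integer such that $\tau q'$ is an integer. Then $q'-q$ is bounded. Since $M$ and $H$ are effective and $M+\tau H$ is ample,
\[
q^n\cdot h^0(X,M)\ \leq\ h^0\bigl(Y,q'(M+\tau H)\bigr)\ =\ \frac{q^n}{n!}\bigl((M+\tau H)^n\bigr)+O(q^{n-1})\ .
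\]
The intersection number is the same on $X$ and on $Y$. Let $q\to\infty$, and then let $\tau\to n/h$. We obtain $n!\cdot h^0(X,M)\leq((M+nL)^n)=\vol(M+nL)$.
\smallskip

\noindent\textbf{The lower bound.} Put $N=M-K_X$. We must show that $n!\cdot h^0(K_X+N)\geq\vol(N-nL)$, and we may assume that $N-nL$ is big. Both sides are unchanged when we pull back $N$ and $L$ to a smooth birational model. Fix $\varepsilon>0$. By Fujita approximation we may assume that
\[
N-nL\sim_\QQ B_0+G\ ,
\]
where $B_0$ is an ample $\QQ$-divisor, $G$ is an effective $\QQ$-divisor, and $(B_0^n)>\vol(N-nL)-\varepsilon$.

Let $\eta>0$ be small and rational. Then $L+\eta B_0$ is ample and admissible. Choose $h$ such that $H=h(L+\eta B_0)$ is very ample, and choose a rational $\tau>n/h$ close to $n/h$. The $\QQ$-divisor $B=B_0+nL-\tau H$ is then close to $B_0$. Thus we can arrange that $B$ is ample and
\[
N\sim_\QQ\tau H+B+G\ ,\qquad(B^n)>\vol(N-nL)-\varepsilon\ .
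\]
Fix an integer $e>0$ such that $e\tau$, $eB$ and $eG$ are integral and $eN\sim e\tau H+eB+eG$.

Let $Y$ be a general reduction of all these data. Then $B$ is ample on $Y$, and $h^0(Y,K_Y+N)=h^0(X,K_X+N)$. For large $q$, Theorem \ref{thm:jets} again provides sections $g_i$ as in \eqref{eq:basis}. Let $F:Y\to Y$ be the $q$-th power Frobenius. The iterated Cartier operator is a nonzero map $F_*\omega_Y\to\omega_Y$. Twisting by $N$ gives a nonzero map
\[
\Tr:F_*\cO_Y(K_Y+qN)\longrightarrow\cO_Y(K_Y+N)\ .
\]
Consider the semilinear map
\[
H^0\bigl(Y,K_Y+qN-\lfloor\tau q\rfloor H\bigr)\longrightarrow H^0(Y,K_Y+N)^{\oplus q^n}\ ,\qquad s\longmapsto\bigl(\Tr(g_is)\bigr)_i\ .
\]
If $s\neq0$, then the $g_is$ form a basis of the generic stalk of $F_*\cO_Y(K_Y+qN)$, and $\Tr$ cannot kill all of them. Hence the map is injective.

Write $q=ej+i$ with $0\leq i<e$. Then
\[
K_Y+qN-\lfloor\tau q\rfloor H\ \sim\ \bigl(K_Y+iN-\lfloor\tau i\rfloor H\bigr)+j\cdot eB+j\cdot eG\ .
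\]
The first term takes finitely many values and the last one is effective. Asymptotic Riemann--Roch for the ample divisor $eB$ now gives
\[
\frac{q^n}{n!}(B^n)+O(q^{n-1})\ \leq\ q^n\cdot h^0(X,K_X+N)\ .
\]
Let $q\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KM}]
Let $\pi:Y\to X$ be a resolution of singularities. Then $\pi^*L$ is a big and nef line bundle with self-intersection $(L^n)$, and $h^0(X,mL)\leq h^0(Y,m\pi^*L)$. Apply the upper bound of Theorem \ref{thm:main} to $M=m\pi^*L$.
\end{proof}

\section{Examples}\label{s:examples}
The examples in this section show how much room there is in the constants and in the hypothesis of Theorem \ref{thm:main}.

\begin{example}[Projective space]
Let $X=\PP^n$, $L=\cO(1)$ and $M=mL$ with $m\geq-1$. Theorem \ref{thm:main} reads
\[
(m+1)^n\ \leq\ (m+1)(m+2)\cdots(m+n)\ \leq\ (m+n)^n\ .
\]
Suppose that we replace $nL$ by $\lambda L$. If $\lambda<n$, the lower bound fails at $m=-1$, where $h^0(M)=0$ and $\vol(M-K_X-\lambda L)=(n-\lambda)^n>0$. If $\lambda<\frac{n+1}2$, the upper bound fails for large $m$, as one sees from the coefficients of $m^{n-1}$. The same remark applies to Theorem \ref{thm:KM}.\qed
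\end{example}

\begin{example}[Proper subvarieties matter]
Let $X=\PP^1\times\PP^1$, and let $L$ be a $\QQ$-divisor of bidegree $(1/a,a)$ for an integer $a>2$. It is ample and $(L^2)=2$, but it is not admissible. For $M$ of bidegree $(0,j)$ with $j\geq0$ we have
\[
2\cdot h^0(M)=2j+2\qquad\text{and}\qquad\vol(M+2L)=\frac{4j}a+8\ .
\]
The upper bound fails for large $j$. By increasing $a$, we see that no fixed multiple of $L$ would work. Thus admissibility cannot be weakened to the single condition $(L^n)\geq1$.\qed
\end{example}

\section{Applications}\label{s:applications}
We give two applications. The first makes \eqref{eq:KM} explicit, along with its analogues for adjoint and pluricanonical series. The second applies Theorem \ref{thm:main} on all birational models of a Fano manifold.

\subsection{Explicit Riemann--Roch type inequalities}

\begin{corollary}
Let $X$ be a complex projective manifold of dimension $n$, and let $L$ be a line bundle on $X$.
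\begin{enumerate}
\item If $L$ is ample, $d=(L^n)$ and $\xi=(K_X\cdot L^{n-1})$, then for all $m\geq0$
\[
d(m+1)^n-n\bigl(\xi+(n+1)d\bigr)(m+1)^{n-1}\ \leq\ n!\cdot h^0(mL)\ \leq\ d(m+n)^n\ .
\]
\item If $L$ is big and nef, then $n!\cdot h^0(K_X+mL)\geq(m-n)^n(L^n)$ for all $m\geq n$.
\smallskip

\item If $K_X$ is big and nef, then for all $m\geq n+1$
\[
(m-n-1)^n(K_X^n)\ \leq\ n!\cdot h^0(mK_X)\ \leq\ (m+n)^n(K_X^n)\ .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Only the lower bound in $(1)$ is not immediate from Theorem \ref{thm:main}. The divisor $B=K_X+(n+1)L$ is nef by the cone theorem, and $mL-K_X-nL=(m+1)L-B$. Now use the inequality $\vol(B'-B)\geq(B'^n)-n(B'^{n-1}\cdot B)$, valid for nef divisors $B$ and $B'$ by \cite[\S2.2]{Laz04}.
\end{proof}

\subsection{Stability thresholds of Fano manifolds}
Let $X$ be a Fano manifold of dimension $n$, and let $L=-K_X$. For a prime divisor $E$ on a smooth projective birational model $\pi:Y\to X$, write $A(E)=A(\ord_E)$ and
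\[
S_m(E)\deq\frac{\sum_{j\geq1}h^0(m\pi^*L-jE)}{m\cdot h^0(mL)}\ ,\qquad S(E)\deq\frac1{(L^n)}\int_0^\infty\vol(\pi^*L-tE)\,dt\ .
\]
The thresholds of \cite{FO18,BJ20} are $\delta_m(X)=\inf_EA(E)/S_m(E)$ and $\delta(X)=\inf_EA(E)/S(E)$. Blum and Jonsson \cite{BJ20} prove that $\delta_m(X)\to\delta(X)$, and that $\delta(X)^n(L^n)\leq(n+1)^n$. In particular $\delta(X)\leq n+1$. Rates of convergence on a fixed variety are studied in \cite{JRT24,Pen25}. The following estimate is explicit and depends only on the dimension.

\begin{corollary}[Uniform convergence of stability thresholds]
For every Fano manifold $X$ of dimension $n$ and every $m>2n$,
\[
\Bigl(\frac{m-2n}{m+n}\Bigr)^{n+1}\ \leq\ \frac{\delta_m(X)}{\delta(X)}\ \leq\ \Bigl(\frac{m+n}{m-2n}\Bigr)^{n+1}\ .
\]
\end{corollary}

\begin{proof}
Put $d=(L^n)$ and $\mu=m+1-n$. Theorem \ref{thm:main} on $X$ gives
\[
\mu^nd\ \leq\ n!\cdot h^0(mL)\ \leq\ (m+n)^nd\ .
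\]
We also apply the theorem on $Y$, with the big and nef line bundle $\pi^*L$. The upper bound gives
\[
n!\sum_{j\geq1}h^0(m\pi^*L-jE)\ \leq\ \int_0^\infty\vol\bigl((m+n)\pi^*L-tE\bigr)\,dt\ =\ (m+n)^{n+1}d\cdot S(E)\ .
\]
Hence $S_m(E)\leq\frac{(m+n)^{n+1}}{m\mu^n}S(E)$, which implies the inequality on the left.

A section of $m\pi^*L+K_{Y/X}-(j+A(E)-1)E$ descends to a section of $mL$ that vanishes to order at least $j$ along $E$. The lower bound on $Y$ therefore gives
\begin{align*}
n!\sum_{j\geq1}h^0(m\pi^*L-jE)\ &\geq\ \sum_{j\geq1}\vol\bigl(\mu\pi^*L-(j+A(E)-1)E\bigr)\\
&\geq\ \int_{A(E)}^\infty\vol(\mu\pi^*L-tE)\,dt\ \geq\ \mu^nd\cdot\bigl(\mu S(E)-A(E)\bigr)\ .
\end{align*}
Divide by $n!\cdot m\cdot h^0(mL)\cdot A(E)$ and take the supremum over $E$. Since $\mu-\delta(X)\geq m-2n>0$, we find
\[
\frac1{\delta_m(X)}\ \geq\ \frac{\mu^n}{m(m+n)^n}\cdot\frac{\mu-\delta(X)}{\delta(X)}\ \geq\ \Bigl(\frac{m-2n}{m+n}\Bigr)^{n+1}\frac1{\delta(X)}\ .\qedhere
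\]
\end{proof}

\end{document}
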